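\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\makeatletter
\def\part{\@startsection{part}{0}%
  \z@{\linespacing\@plus\linespacing}{.5\linespacing}%
  {\normalfont\bfseries\centering}}
\makeatother

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\DD}{\mathbb D}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\ve}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\rH}{\rho_{\mathbb H}}

\begin{document}
\title{Symmetry breaking in hyperbolic zero packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyperbolic zero packing asks how well the modulus of a holomorphic function
on the disc can approximate the hyperbolic metric. The minimal discrepancy is
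$1-\Sigma^2$, where $1+\Sigma^2k^2+o(k^2)$ is the maximal dimension of a
$k$-quasicircle. By analogy with Abrikosov's vortex lattice, Hedenmalm
proposed to look for the extremal function among automorphic forms.

In Part~I we prove that it cannot be found there. For every field strength and
every exponent, all automorphic forms for Fuchsian lattices, and more
generally all M\"obius invariant random functions, miss the optimum by a
uniform amount. The optimum is attained by a random function whose law has
exactly the $ax+b$ group as its group of symmetries.

In Part~II we estimate the discrepancy of a form for the triangle group
$(2,3,12)$. This gives $\Sigma^2>0.947$, improving the bound $0.87913$ of
Astala, Ivrii, Per\"al\"a and Prause.
\end{abstract}

\maketitle
\tableofcontents

\part*{Introduction}

The modulus of a holomorphic function $f$ on the unit disc $\DD$ is never equal
to $(1-|z|^2)^{-1}$, since the curvature of $|f(z)||dz|$ sits at the zeros
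of~$f$ while that of the hyperbolic metric is spread out evenly.
Hedenmalm~(\cite{He}) measures the unavoidable error by the density
\[
\rH=\liminf_{r\to1}\ \inf_f\ \frac1{\log\frac1{1-r^2}}
\int_{|z|<r}\bigl((1-|z|^2)|f(z)|-1\bigr)^2\,\frac{dx\,dy}{\pi(1-|z|^2)}
\]
and calls its determination the problem of \emph{hyperbolic zero packing}. It
belongs to a family of problems in which $(1-|z|^2)|f|$ is replaced by
$(1-|z|^2)^\alpha|f|^\beta$, with a field strength $\alpha>0$ and an exponent
$\beta>0$. The number $\rH$ matters in quasiconformal geometry because
$1-\rH$ is the universal asymptotic variance $\Sigma^2$
(\cite{He},~\cite{We}), and because the maximal dimension of a $k$-quasicircle
is $1+\Sigma^2k^2+o(k^2)$~(\cite{Iv1}).

The planar version of the problem goes back to Abrikosov, and there the
natural candidate is a theta function vanishing on the triangular lattice.
Accordingly, Hedenmalm proposes in \cite[\S1.5]{He} to model the hyperbolic
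minimizers by an automorphic form with character for a cocompact Fuchsian
group, preferably one whose zeros form an equilateral triangular lattice.
This leaves two questions. Is a periodic function optimal, or can periodic
functions at least approach the optimum? And what value does the triangular
lattice give? We treat the first question in Part~I and the second in Part~II.

\medskip
{\bf Periodic functions are not optimal.} Write $\rho_{\alpha,\beta}$ for the
minimal density with parameters $\alpha$ and $\beta$, so that
$\rH=\rho_{1,1}$. We call $f$ \emph{periodic} if $(1-|z|^2)^\alpha|f|^\beta$ is
invariant under a Fuchsian group of finite covolume.
\begin{itemize}
\item For all $\alpha,\beta>0$ there is a $\delta>0$ such that every periodic
function, whatever its group, has discrepancy at least
$\rho_{\alpha,\beta}+\delta$ (Corollary~\ref{cor:periodic}).
\item The same bound holds for every random holomorphic function with a
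M\"obius invariant law (Theorem~\ref{thm:main}\,(i)).
\item The value $\rho_{\alpha,\beta}$ is attained by a random function whose
law is invariant under the stabilizer of one boundary point, and under no other
M\"obius transformation (Theorem~\ref{thm:main}\,(ii)).
\end{itemize}

The reason is that the measure $dx\,dy/(1-|z|^2)$ is not M\"obius invariant.
Seen from a point near the circle, it singles out the direction in which the
origin lies, and the Euler--Lagrange equation depends on this direction. An
invariant minimizer would have to satisfy the equations for all directions at
once. These have no common non-zero solution, because their average is an
injective transform of Berezin type.

The use of invariant probability measures for packing problems in hyperbolic
space is due to Bowen and Radin~(\cite{BR}). The Euler--Lagrange equation for
a fixed radius~$r$, in terms of a Bergman projection, is
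in~\cite[\S1.5]{He}. Our third statement is close in spirit to the fractal
approximation of~\cite{AIPP} and to the box lemma of~\cite{Iv1}, which show
that $\Sigma^2$ is approached by Beltrami coefficients periodic under a grid of
boxes. Beltrami coefficients invariant under Fuchsian groups are also
considered in~\cite{AIPP}. They have weight~$4$, whereas the periodic functions
relevant to $\rH$ have weight~$2$, so that is a different question.

\medskip
{\bf The triangular lattice.} The bounds given in~\cite{He} are
$3.21\cdot10^{-5}<\rH\le0.12087$. The upper one comes from the estimate
$\Sigma^2\ge0.87913$ of Astala, Ivrii, Per\"al\"a and Prause~(\cite{AIPP}). The
form whose zeros are a triangular lattice of the right density is the derivative
of the function that Ahlfors and Grunsky~(\cite{AG}) used for Bloch's
constant. Its twelvefold symmetry allows us to estimate its discrepancy by hand.
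\begin{itemize}
\item We have $\rH<0.053$, and hence $\Sigma^2>0.947$
(Theorem~\ref{thm:AG} and Corollary~\ref{cor:Sigma}).
\item For all small $k$ there are $k$-quasicircles of dimension larger than
$1+0.947\,k^2$, and the constant in Makarov's law of the iterated logarithm
is larger than $0.973$ (Corollary~\ref{cor:appl}).
\end{itemize}

We do not determine $\rH$, and the gap $\delta$ comes from a compactness
argument and is not explicit. Maximal asymptotic variance is also the subject
of the recent preprint~\cite{He2}, with which we have not compared our
numerical bounds. By Part~I, any lower bound for $\Sigma^2$ that is given by
the discrepancy of periodic functions is strictly smaller than $\Sigma^2$.

\part*{Part I: Zero packing and invariant states}

In Section~\ref{sec:states} we pass from functions to random functions and
state the main theorem. Sections~\ref{sec:cost} and~\ref{sec:proj} construct a
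perturbation that lowers the discrepancy of an invariant random function, and
Section~\ref{sec:gap} shows that the gain is uniform. An optimal random
function is constructed in Section~\ref{sec:optimal}.

\section{The discrepancy of functions and of states}\label{sec:states}

Throughout Part~I we fix $\alpha,\beta>0$ and put $m=\alpha/\beta$. The
letter~$K$ denotes positive constants that depend only on $\alpha$ and~$\beta$
and may change from line to line. We write $\DD_r=\{|z|<r\}$ and
\[
dA=\frac{dx\,dy}{\pi},\qquad d\mu=\frac{dA}{1-|z|^2},\qquad
d\nu=m(1-|z|^2)^{m-1}dA .
\]
Thus $\nu$ is a probability measure, and $L(r):=\mu(\DD_r)=\log\frac1{1-r^2}$.
For $f$ holomorphic in~$\DD$ and $v\in\CC$ we set
\[
\wt f(z)=(1-|z|^2)^mf(z),\qquad C(v)=(|v|^\beta-1)^2 .
\]
The discrepancy of $f$ on $\DD_r$ and the minimal density are
\[
\cE_r(f)=\frac1{L(r)}\int_{\DD_r}C(\wt f\,)\,d\mu,\qquad
\rho=\rho_{\alpha,\beta}=\liminf_{r\to1}\ \inf_f\ \cE_r(f).
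\]
The infimum is the same over polynomials and over all holomorphic functions
in~$\DD$, since Taylor series converge uniformly on $\DD_r$.

Let $G$ be the group of holomorphic automorphisms of $\DD$ and $P\subset G$ the
stabilizer of the boundary point $-1$. The group $P$ is isomorphic to the
$ax+b$ group and is transitive on~$\DD$. Let $\cX$ be the space of holomorphic
functions on~$\DD$, with the topology of locally uniform convergence, modulo
multiplication by constants of modulus one. It is a Polish space, and
\[
f|\ph=(f\circ\ph)\,(\ph')^m\qquad(\ph\in G)
\]
defines a continuous right action of $G$ on it. We have
\begin{equation}\label{eq:action}
\wt{f|\ph}=(\wt f\,)^\ph,\qquad\text{where}\quad
w^\ph:=(w\circ\ph)\,\bigl(\ph'/|\ph'|\bigr)^m .
\end{equation}

A \emph{state} is a Borel probability measure $\pi$ on $\cX$. We regard it as a
random holomorphic function~$f$, choosing the constant of modulus one uniformly
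at random, and we define its discrepancy by
\[
\cE(\pi)=\EE\,C(f(0)).
\]
If $\pi$ is invariant under $P$, and in particular if it is invariant under $G$,
then the law of $|\wt f(z)|$ is independent of~$z$. In this case
$\EE\,\cE_r(f)=\cE(\pi)$ for every $r$, and therefore
\begin{equation}\label{eq:trivial}
\rho\le\cE(\pi).
\end{equation}

\begin{Thm}\label{thm:main}
Let $\alpha,\beta>0$.
\begin{itemize}
\item[(i)] There is a $\delta=\delta(\alpha,\beta)>0$ such that
$\cE(\pi)\ge\rho_{\alpha,\beta}+\delta$ for every $G$-invariant state~$\pi$.
\item[(ii)] There is a state $\pi$ with $\cE(\pi)=\rho_{\alpha,\beta}$ whose
stabilizer in $G$ is exactly~$P$.
\end{itemize}
\end{Thm}

\begin{Cor}\label{cor:periodic}
Let $f$ be holomorphic in $\DD$, and suppose that $|\wt f|$ is invariant under a
lattice $\Gamma\subset G$. Let $\cE(f)$ be the mean of $C(\wt f\,)$ over
$\Gamma\backslash\DD$ with respect to hyperbolic area. Then
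\[
\liminf_{r\to1}\cE_r(f)\ \ge\ \cE(f)\ \ge\ \rho_{\alpha,\beta}+\delta(\alpha,\beta).
\]
\end{Cor}

\begin{proof}
For $\gamma\in\Gamma$ the functions $f|\gamma$ and $f$ have the same modulus,
so they agree in~$\cX$. The image of the Haar probability measure of
$\Gamma\backslash G$ under $\ph\mapsto f|\ph$ is then a $G$-invariant state with
discrepancy $\cE(f)$. This gives the second inequality. The circles $|z|=r$
equidistribute in $\Gamma\backslash\DD$ as $r\to1$~(\cite{EM}). Applying this
to compactly supported minorants of $C(\wt f\,)\ge0$ gives the first.
\end{proof}

We will need to know that the zero function, which has discrepancy $C(0)=1$, is
not optimal.

\begin{Lemma}\label{le:less1}
We have $\rho<1$.
\end{Lemma}

\begin{proof}
Let $g(z)=\sum_{k\ge0}2^{km}z^{2^k}$. Then $\wt g$ is bounded, since
$\sum_k2^{km}e^{-2^k(1-|z|)}\le K(1-|z|)^{-m}$. For $\frac12\le s<1$ choose $k$
with $\frac12<2^k(1-s)\le1$. Keeping only the $k$-th term in Parseval's formula,
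we see that the mean of $|\wt g|^2$ on $|z|=s$ is at least $4^{-m}/16$. Since
$\wt g$ is bounded, the mean of $|\wt g|^\beta$ on these circles is at least some
$c>0$. The mean of $C(\ve\wt g)$ on them is therefore at most
$1-2c\ve^\beta+K\ve^{2\beta}$, which is less than~$1$ for small~$\ve>0$.
\end{proof}

\section{Two estimates for the cost function}\label{sec:cost}

The function $C$ is in general not smooth at the origin, so we cut off its
gradient there. For $0\le t\le1$ let
\[
W_t(v)=\begin{cases}2\beta\,(|v|^\beta-1)\,|v|^{\beta-2}\,v&\text{if }|v|>t,\\
0&\text{if }|v|\le t.\end{cases}
\]
For $0<t\le1$ the second derivatives will be controlled by
\[
H_t(v)=(|v|+t)^{\beta-2}+(1+|v|)^{2\beta}.
\]
We also fix the exponent $q=1+1/(2\beta+1)$. It satisfies $1<q<2$ and
$q(2\beta-1)\le2\beta$.

\begin{Lemma}\label{le:taylor}
Let $0<t\le\ve\le1$ and $v,h\in\CC$ with $|h|\le\ve$. Then
\begin{align}
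C(v+h)&\le C(v)+\operatorname{Re}\bigl(W_t(v)\,\bar h\bigr)+K\ve^2H_t(v),
\label{eq:taylor}\\
|W_t(v)|^q&\le K\,H_t(v).\label{eq:Wq}
\end{align}
\end{Lemma}

\begin{proof}
For $|v|>t$ the numbers $|v|$ and $|v|+t$ agree up to a factor~$2$, so that
\begin{equation}\label{eq:compare}
|v|^{\beta-2}+|v|^{2\beta-2}\le K H_t(v)\qquad(|v|>t).
\end{equation}
If $|v|\ge2\ve$, then $W_t(v)$ is the gradient of $C$ at $v$, and on the segment
from $v$ to $v+h$ the Hessian of $C$ is bounded by $K$ times the left side
of~\eqref{eq:compare}. So~\eqref{eq:taylor} is Taylor's formula.

If $|v|<2\ve$, then $|C(v+h)-C(v)|\le K\ve^\beta$. This is at most
$K\ve^2H_t(v)$, because $H_t\ge1$ when $\beta\ge2$ and because $|v|+t\le3\ve$ when
$\beta<2$. Moreover $|W_t(v)\bar h|$ is zero for $|v|\le t$ and is at most
$K\ve^2|v|^{\beta-2}\le K\ve^2H_t(v)$ for $t<|v|<2\ve$. This
proves~\eqref{eq:taylor}.

For $|v|\ge1$, inequality~\eqref{eq:Wq} follows from $q(2\beta-1)\le2\beta$. For
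$t<|v|<1$ we have $|W_t(v)|^q\le K|v|^{q(\beta-1)}$. This is bounded if
$\beta\ge1$, and it is at most $K|v|^{\beta-2}$ if $\beta<1$, since then
$q(1-\beta)\le2-\beta$.
\end{proof}

The next lemma says that a nearly optimal function is rarely very small.
Otherwise we could improve it by adding noise.

\begin{Lemma}\label{le:noise}
Let $0<t\le1$ and let $\pi$ be a $G$-invariant state with $\cE(\pi)\le\rho+t^2$.
Then $\EE\,H_t(f(0))\le K$.
\end{Lemma}

\begin{proof}
Since $(1+|v|)^{2\beta}\le K(1+C(v))$ and $\cE(\pi)\le2$, we have
$\EE(1+|f(0)|)^{2\beta}\le K$. This suffices if $\beta\ge2$, so assume that
$\beta<2$.

Let $\gamma,\gamma_0,\gamma_1,\dots$ be standard complex Gaussian variables
($\EE|\gamma|^2=1$), independent of each other and of~$f$. Consider the Gaussian
analytic function
\[
g(z)=\sum_{n\ge0}\binom{2m+n-1}{n}^{1/2}\gamma_n\,z^n .
\]
Each $\wt g(z)$ has the law of $\gamma$. Hence
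$\EE\,\cE_r(f+tg)=\EE\,C(f(0)+t\gamma)$ for all~$r$, and
\begin{equation}\label{eq:noise}
\rho\le\EE\,C(f(0)+t\gamma).
\end{equation}
The distribution $\partial\bar\partial C$ is the locally integrable function
\[
\beta^2|v|^{2\beta-2}-\tfrac12\beta^2|v|^{\beta-2}\ \le\
K(1+|v|)^{2\beta}-\tfrac14\beta^2|v|^{\beta-2}.
\]
(For the inequality, distinguish $|v|^\beta\le\frac14$ from $|v|^\beta>\frac14$.)
The event $|\gamma|\le1$ has probability greater than $\frac12$. So the heat
equation gives, for fixed~$v$,
\begin{align*}
\EE\,C(v+t\gamma)-C(v)&=\int_0^{t^2}\EE\,(\partial\bar\partial C)(v+\sqrt s\,\gamma)\,ds\\
&\le t^2\Bigl(K(1+|v|)^{2\beta}-\tfrac18\beta^2(|v|+t)^{\beta-2}\Bigr).
\end{align*}
We put $v=f(0)$ and take the expectation. By~\eqref{eq:noise} and the hypothesis,
the left side becomes at least $-t^2$. Therefore $\EE(|f(0)|+t)^{\beta-2}\le K$.
\end{proof}

\section{A Bergman projection and the first variation}\label{sec:proj}

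For $w\in L^1(\nu)$ define
\[
Tw(z)=(1-|z|^2)^m\int_\DD\frac{w(\eta)\,d\nu(\eta)}{(1-z\bar\eta)^{2m+1}}
=\int_\DD k(z,\eta)\,w(\eta)\,d\mu(\eta),
\]
where
\[
k(z,\eta)=\frac{m\,(1-|z|^2)^m(1-|\eta|^2)^m}{(1-z\bar\eta)^{2m+1}}
=\overline{k(\eta,z)} .
\]
Up to normalization this is a weighted Bergman projection. By construction
$Tw=\wt h$ for a holomorphic function~$h$.

\begin{Lemma}\label{le:kernel}
There is a constant $K_1$, depending only on $m$, such that for all $z\in\DD$ and
$0<r<1$
\[
\int_\DD|k(z,\eta)|\,d\mu(\eta)\le K_1,\qquad
\int_{\DD_r}\int_{\DD\smallsetminus\DD_r}|k(\zeta,\eta)|\,d\mu(\eta)\,d\mu(\zeta)\le K_1 .
\]
\end{Lemma}

\begin{proof}
The mean of $|1-z\bar\eta|^{-2m-1}$ over the circle $|\eta|=u$ is at most
$K(1-|z|u)^{-2m}$ (\cite[Theorem~1.7]{HKZ}). The first claim now follows from
\[
\int_0^1(1-u)^{m-1}(1-|z|u)^{-2m}\,du\le K(1-|z|)^{-m},
\]
which one sees by splitting the integral at $u=|z|$. Using $1-su\ge1-s$, we bound
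the double integral by
$K\int_0^r(1-s)^{-m-1}ds\cdot\int_r^1(1-u)^{m-1}du\le K$.
\end{proof}

The operator $T$ does not commute with $G$, and the whole proof rests on the
precise form of this failure. Let $\ph_z(\zeta)=(\zeta+z)/(1+\bar z\zeta)$.
In~\eqref{eq:action} we use the branch
$(\ph_z'/|\ph_z'|)^m=(1+z\bar\zeta)^m(1+\bar z\zeta)^{-m}$. The substitution
$\eta=\ph_z(\zeta)$ satisfies
\[
d\nu(\eta)=\frac{(1-|z|^2)^{m+1}}{|1+\bar z\zeta|^{2m+2}}\,d\nu(\zeta),\qquad
1-z\bar\eta=\frac{1-|z|^2}{1+z\bar\zeta},
\]
and so it gives
\begin{equation}\label{eq:Tcov}
Tw(z)=\int_\DD\frac{w^{\ph_z}(\zeta)}{1+\bar z\zeta}\,d\nu(\zeta).
\end{equation}
The denominator records the position of the origin as seen from~$z$. Omitting it,
we obtain a second transform
\begin{equation}\label{eq:B}
Bw(z):=\int_\DD w^{\ph_z}\,d\nu=(1-|z|^2)^{m+1}\int_\DD
\frac{w(\eta)\,d\nu(\eta)}{(1-z\bar\eta)^{2m+1}(1-\bar z\eta)} .
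\end{equation}
While $T$ has a large kernel, $B$ has none. The argument is the usual one for the
Berezin transform.

\begin{Lemma}\label{le:inj}
If $w\in L^1(\nu)$ and $Bw=0$ almost everywhere, then $w=0$ almost everywhere.
\end{Lemma}

\begin{proof}
The last integral in~\eqref{eq:B} is a convergent power series in $z$ and
$\bar z$. The coefficient of $z^j\bar z^{\,l}$ is
$\binom{2m+j}{j}\int w\,\bar\eta^{\,j}\eta^l\,d\nu$. Hence the finite measure
$w\,d\nu$ annihilates all polynomials in $\eta$ and $\bar\eta$, and it vanishes
by the Stone--Weierstrass theorem.
\end{proof}

\begin{Prop}\label{prop:gain}
Let $0<t\le1$ and let $\pi$ be a $G$-invariant state with $\cE(\pi)\le\rho+t^2$.
Put $w=W_t\circ\wt f$. Then
\[
\EE\int_\DD|w|^q\,d\nu\le K\qquad\text{and}\qquad\EE\int_\DD|Bw|\,d\nu\le Kt .
\]
\end{Prop}

\begin{proof}
By invariance, Lemma~\ref{le:noise} and~\eqref{eq:Wq}, we have
\begin{equation}\label{eq:moments}
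\EE\,H_t(\wt f(z))\le K,\qquad\EE|w(z)|^q\le K,\qquad\EE|w(z)|\le K
\qquad(z\in\DD).
\end{equation}
This proves the first claim and shows that $w\in L^1(\nu)$ almost surely.

Since $W_t(e^{i\theta}v)=e^{i\theta}W_t(v)$, replacing $f$ by $f|\ph$ replaces
$w$ by $w^\ph$. So $w^\ph$ has the same law as $w$ for every $\ph\in G$. In
particular the number
\[
b:=\EE|Bw(z)|=\EE\Bigl|\int_\DD w\,d\nu\Bigr|
\]
does not depend on $z$, and we have to show that $b\le Kt$. We apply the
invariance to~\eqref{eq:Tcov}, first for $\ph_z$ and then for a rotation, and
find
\[
\EE|Tw(z)|=\EE\Bigl|\int_\DD\frac{w(\zeta)\,d\nu(\zeta)}{1+e^{i\theta}\bar z\zeta}\Bigr|
\qquad\text{for every }\theta .
\]
The mean of $(1+e^{i\theta}\bar z\zeta)^{-1}$ over $\theta$ is $1$. The triangle
inequality therefore gives
\begin{equation}\label{eq:Tb}
\EE|Tw(z)|\ge b\qquad(z\in\DD).
\end{equation}

Now fix $r<1$ and let $w_r=w\cdot1_{\DD_r}$. Define $v=Tw_r/|Tw_r|$ at the points
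of $\DD_r$ where $Tw_r\ne0$, and $v=0$ elsewhere. Let $h$ be the holomorphic
function with $\wt h=Tv/K_1$. Then $|\wt h|\le1$ by Lemma~\ref{le:kernel}. Since
$k$ is Hermitian,
\[
K_1\int_{\DD_r}w\,\overline{\wt h}\,d\mu=\int_{\DD_r}|Tw_r|\,d\mu
\ge\int_{\DD_r}|Tw|\,d\mu-\int_{\DD_r}|T(w-w_r)|\,d\mu .
\]
By~\eqref{eq:Tb}, \eqref{eq:moments} and the second estimate of
Lemma~\ref{le:kernel}, the expectation of the right side is at least $bL(r)-K$.
We apply~\eqref{eq:taylor} with $\ve=t$ to the increment $-t\wt h(z)$, integrate
over $\DD_r$ and use~\eqref{eq:moments} again. The result is
\[
\inf_g\cE_r(g)\ \le\ \EE\,\cE_r(f-th)\ \le\
\cE(\pi)-\frac t{K_1}\Bigl(b-\frac K{L(r)}\Bigr)+Kt^2 .
\]
As $r\to1$ this gives $\rho\le\rho+t^2-tb/K_1+Kt^2$, so $b\le Kt$.
\end{proof}

\section{The gap}\label{sec:gap}

It remains to see that $Bw$ cannot be small. This is a statement about single
functions.

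\begin{Lemma}\label{le:compact}
Given $\kappa<1$ and $N<\infty$, there is a $c\in(0,1]$ with the following
property. If $f$ is holomorphic in $\DD$, if $0<t\le c$, and if
$w=W_t\circ\wt f$ satisfies
\begin{equation}\label{eq:good}
\int_\DD C(\wt f\,)\,d\nu\le\kappa,\qquad\int_\DD|w|^q\,d\nu\le N,
\end{equation}
then $\int_\DD|Bw|\,d\nu\ge c$.
\end{Lemma}

\begin{proof}
Otherwise there are functions $f_n$ and numbers $t_n\to0$
satisfying~\eqref{eq:good} with $\int|Bw_n|\,d\nu\to0$. The integrals
$\int|\wt f_n|^{2\beta}d\nu$ are bounded and $|f_n|^{2\beta}$ is subharmonic, so
we may assume that $f_n\to f$ locally uniformly. By Fatou's lemma
$\int C(\wt f\,)\,d\nu\le\kappa<C(0)$. Hence $f$ is not identically zero.

Outside the zeros of $f$, the functions $w_n$ converge pointwise to
$w=W_0\circ\wt f$. They are bounded in $L^q(\nu)$ with $q>1$, so they also
converge in $L^1(\nu)$. For fixed $z$ the kernel in~\eqref{eq:B} is bounded, and
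thus $Bw_n\to Bw$ pointwise. Fatou's lemma and Lemma~\ref{le:inj} now give $w=0$
almost everywhere.

By the definition of $W_0$ this means that $|\wt f|=1$ almost everywhere, and then
everywhere by continuity. So $|f(z)|=(1-|z|^2)^{-m}$ has a strict positive minimum
at $z=0$, which is impossible for a holomorphic function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(i)}]
By Lemma~\ref{le:less1} we can choose $\kappa<1$ and $p>0$ with
$\rho<(1-2p)\kappa$. Let $0<t\le1$ be so small that $\rho+t^2\le(1-2p)\kappa$.
Suppose that $\pi$ is a $G$-invariant state with $\cE(\pi)\le\rho+t^2$.

Since $\EE\int C(\wt f\,)\,d\nu=\cE(\pi)$, Markov's inequality shows that the
first condition in~\eqref{eq:good} holds with probability at least $2p$. By
Proposition~\ref{prop:gain} there is an $N$, independent of $t$ and $\pi$, for
which the second condition fails with probability at most~$p$. Let $c$ be the
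constant of Lemma~\ref{le:compact} for these values of $\kappa$ and~$N$. If
$t\le c$, then that lemma and Proposition~\ref{prop:gain} give
\[
pc\ \le\ \EE\int_\DD|Bw|\,d\nu\ \le\ Kt .
\]
The numbers $p$, $c$ and $K$ depend only on $\alpha$ and $\beta$. So for
sufficiently small $t$ no such state exists, and we can take $\delta=t^2$.
\end{proof}

\section{An optimal state}\label{sec:optimal}

We obtain the optimal state by looking at nearly optimal functions from a random
point, with the origin always kept in the direction of $-1$. Let $R_\theta$ be the
rotation by $\theta$, and let $A_s=\ph_{\tanh(s/2)}$ be the translation by
hyperbolic distance $s$ along the real diameter. In the polar coordinates
$z=R_\theta A_d(0)$ we have $d\mu=\tanh(d/2)\,dd\,d\theta/2\pi$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(ii)}]
Choose radii $r_n=\tanh(S_n/2)\to1$ and functions $f_n$ with
$\cE_{r_n}(f_n)\to\rho$. Then $L(r_n)=S_n+O(1)$. Let $\pi_n$ be the law of
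$f_n|R_\theta A_s$, where $\theta$ and $s$ are independent and uniformly
distributed in $[0,2\pi)$ and $[\sqrt{S_n},S_n-\sqrt{S_n}]$.

For $\zeta\in\DD$ let $d(s)$ be the hyperbolic distance from $0$ to $A_s(\zeta)$.
By the law of cosines, $\cosh d(s)$ is a linear combination of $e^s$ and $e^{-s}$
with positive coefficients depending continuously on~$\zeta$. Hence
\begin{equation}\label{eq:dist}
d(s)=s+c(\zeta)+o(1),\qquad d'(s)=1+o(1)\qquad(s\to\infty),
\end{equation}
locally uniformly in $\zeta$. The argument of $R_\theta A_s(\zeta)$ is uniform and
independent of~$s$. So the law of this point is bounded above by
$(1+o(1))\,1_{\DD_{r_n}}\mu/L(r_n)$, and
\[
\EE_{\pi_n}C(\wt f(\zeta))\le\rho+o(1)\qquad(n\to\infty),
\]
locally uniformly in~$\zeta$. Since $|f|^{2\beta}$ is subharmonic, the supremum of
$|f|$ on any compact set is bounded in probability. By Montel's theorem the
sequence $\pi_n$ is tight. Let $\pi$ be the weak limit of a subsequence. As
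$f\mapsto C(f(0))$ is continuous and non-negative, we have $\cE(\pi)\le\rho$.

Let $\psi\in P$ and write $A_s\psi=R_{a(s)}A_{d(s)}R_{b(s)}$, where $d(s)$ is as
in~\eqref{eq:dist} for $\zeta=\psi(0)$. Evaluating the inverses of both sides
at~$0$ gives
\[
\psi^{-1}\bigl(-\tanh(s/2)\bigr)=-e^{-ib(s)}\tanh\bigl(d(s)/2\bigr).
\]
Since $\psi$ fixes $-1$, it follows that $e^{ib(s)}\to1$. With $c=c(\psi(0))$ we
can therefore write
\[
(f_n|R_\theta A_s)|\psi=(f_n|R_{\theta+a(s)}A_{s+c})|\chi_s,
\]
where $\chi_s$ tends to the identity as $s\to\infty$. The laws of
$(\theta+a(s),s+c)$ and of $(\theta,s)$ differ by $O(1/S_n)$ in total variation.
So along our subsequence the right side converges in law to $\pi$, while the left
side converges to the translate of $\pi$ by~$\psi$.

Thus $\pi$ is $P$-invariant, and $\cE(\pi)=\rho$ by~\eqref{eq:trivial}. The
subgroup $P$ is maximal in $G$, because $G$ is doubly transitive on the circle.
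By part~(i) the stabilizer of $\pi$ is not $G$, so it is~$P$.
\end{proof}

\part*{Part II: The triangular lattice and the dimension of quasicircles}

From now on $\alpha=\beta=1$, so that $\rho=\rH$ and periodic functions are forms
of weight~$2$ with a unitary character. Although none of them is optimal, the one
attached to the triangular lattice gives a good explicit bound. We prove this in
Section~\ref{sec:AG} and draw the consequences in Section~\ref{sec:appl}.

\section{Example: the triangle group $(2,3,12)$}\label{sec:AG}

\subsection{The Ahlfors--Grunsky function}
Tile $\DD$ by equilateral hyperbolic triangles with angles $\pi/6$, with one vertex
at~$0$. Following~\cite{AG}, map one tile conformally onto a Euclidean equilateral
triangle, sending vertices to vertices and $0$ to~$0$. Schwarz reflection extends
this map to a holomorphic function $\Phi:\DD\to\CC$, which doubles the angles at
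the vertices.

By the uniqueness of the conformal map, $\Phi$ also respects the symmetries of the
tile. So it intertwines every symmetry of the tiling with a Euclidean isometry, and
\[
F(z)=(1-|z|^2)\,|\Phi'(z)|
\]
is invariant under the reflection group of the triangle with angles $\pi/12$,
$\pi/2$, $\pi/3$. In particular $\Phi'$ is periodic. Since
$\Phi(e^{i\pi/6}z)=e^{i\pi/3}\Phi(z)$ and $\Phi'$ has a simple zero at~$0$, we can
rescale $\Phi$ so that
\[
\Phi'(z)=z\,u(z),\qquad u(z)=1+\sum_{n\ge1}u_nz^{12n}.
\]
Writing $s=|z|^2$, we then have
\[
F=F_0(s)\,|u|,\qquad F_0(s)=\sqrt s\,(1-s)\le\frac2{3\sqrt3}<0.385 .
\]

Let $Q$ be the regular $12$-gon formed by the $24$ small triangles around~$0$. Its
hyperbolic area is $2\pi$, so it has mass $\frac12$ for the invariant measure
$d\lambda=dA/(1-|z|^2)^2$. The hyperbolic cosines of its inradius and circumradius
are $\cos\frac\pi3/\sin\frac\pi{12}$ and $\cot\frac\pi3\cot\frac\pi{12}$. In terms
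of $s$ this says that
\[
\{s\le a\}\subset Q\subset\{s\le b\},\qquad
a=\sqrt3-\sqrt2=0.31783\ldots,\quad b=\tfrac{\sqrt3-1}2=0.36602\ldots
\]

\subsection{The discrepancy}
The gaps in the power series of $u$ make $F$ almost radial on~$Q$.

\begin{Lemma}\label{le:radial}
We have $F<0.392$ on $\DD$, and $F>0.37$ for $a\le s\le b$. On every circle
$|z|^2=s\le a$ the mean of $|u|$ is at least $1$ and the mean of $|u|^2$ is at
most $1.0001$.
\end{Lemma}

\begin{proof}
Let $M$ be the maximum of $F$, which is attained in $Q$, and put
$N^2=\sum_{n\ge1}|u_n|^2(6/7)^{12n}$. Since $F_0(6/7)>0.1322$, Parseval's formula
on the circle $s=6/7$ gives
\begin{equation}\label{eq:parseval}
1+N^2\le(M/0.1322)^2 .
\end{equation}
We have $(7b/6)^6<0.00607$. For $s\le b$ the Cauchy--Schwarz inequality therefore
gives
\[
|u-1|\le N\Bigl(\sum_{n\ge1}(7s/6)^{12n}\Bigr)^{1/2}\le0.0061\,N .
\]
Hence $M\le0.385\,(1+0.0061\,M/0.1322)$, which implies $M<0.392$.

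Inserting this in~\eqref{eq:parseval}, we get $N<2.8$, so $|u-1|<0.02$ for
$s\le b$. The concave function $F_0$ exceeds $0.38$ at $a$ and at $b$, and the
lower bound for $F$ follows. The mean of $|u|$ on a circle is at least $|u(0)|=1$.
For $s\le a$ the mean of $|u|^2$ is at most $1+N^2(7a/6)^{12}$, and
$(7a/6)^{12}<7\cdot10^{-6}$.
\end{proof}

\begin{Thm}\label{thm:AG}
The periodic function $f=2.92\,\Phi'$ has discrepancy $\cE(f)<0.053$.
\end{Thm}

\begin{proof}
Put $c=2.92$, so that $\cE(f)=2\int_Q(cF-1)^2\,d\lambda$. The integrals
$I_j=\int_0^aF_0(s)^j\,(1-s)^{-2}\,ds$ are elementary:
\begin{align*}
I_0&=\frac a{1-a}=0.4659258\ldots,\\
I_1&=\log\frac{1+\sqrt a}{1-\sqrt a}-2\sqrt a=0.1491456\ldots,\\
I_2&=\frac{a^2}2=0.0505102\ldots
\end{align*}
By Lemma~\ref{le:radial}, the inscribed disc contributes
\[
\int_{s\le a}(cF-1)^2\,d\lambda\ \le\ 1.0001\,c^2I_2-2cI_1+I_0\ <\ 0.0257 .
\]
The rest of $Q$ has mass $\frac12-I_0<0.0341$, and there $0<cF-1<0.145$ by the same
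lemma. It contributes less than $0.0008$. Altogether
$\cE(f)<2\,(0.0257+0.0008)=0.053$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The universal asymptotic variance}
The asymptotic variance of a Bloch function $g$, introduced by
McMullen~(\cite{McM}), is
\[
\sigma^2(g)=\limsup_{r\to1}\frac1{2\pi\,|\log(1-r)|}\int_0^{2\pi}|g(re^{i\theta})|^2\,d\theta .
\]
The constant $\Sigma^2$ is the supremum of $\sigma^2(g)$ over the Bergman
projections $g(z)=\int_\DD\omega(\eta)(1-z\bar\eta)^{-2}\,dA(\eta)$ of measurable
functions with $|\omega|\le1$. Hedenmalm (\cite[\S1.5]{He}), using a theorem of
Wennman~(\cite{We}), proved that $\Sigma^2=1-\rH$. Together with
Corollary~\ref{cor:periodic} and Theorem~\ref{thm:AG} this gives the following.

\begin{Cor}\label{cor:Sigma}
We have
\[
\Sigma^2\ >\ \sup_{f\ \mathrm{periodic}}\bigl(1-\cE(f)\bigr)\ >\ 0.947 .
\]
\end{Cor}

\subsection{Quasicircles and harmonic measure}
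Let $D(k)$ be the supremum of the dimensions of $k$-quasicircles.
Smirnov~(\cite{Sm}) proved that $D(k)\le1+k^2$, and Ivrii~(\cite{Iv1}) proved that
\begin{equation}\label{eq:Ivrii1}
D(k)=1+\Sigma^2k^2+O(k^{8/3-\ve})\qquad(k\to0).
\end{equation}
For a conformal map $h$ of $\DD$, the constant in Makarov's law of the iterated
logarithm is
\[
C_{\mathrm{LIL}}(h)=\operatorname*{ess\,sup}_\theta\ \limsup_{r\to1}
\frac{|\log h'(re^{i\theta})|}{\sqrt{\log\frac1{1-r}\,\log\log\log\frac1{1-r}}}\,.
\]
Let $\mathbf S_k$ be the class of normalized conformal maps with a
$k$-quasiconformal extension, and let $B_k(\tau)$ be its universal integral means
spectrum. By~\cite[Theorem~1.2]{Iv2},
\begin{equation}\label{eq:Ivrii2}
\Sigma^2(k):=\sup_{h\in\mathbf S_k}\sigma^2(\log h')
=\sup_{h\in\mathbf S_k}C_{\mathrm{LIL}}(h)^2=\lim_{\tau\to0}\frac{4B_k(\tau)}{|\tau|^2}.
\end{equation}
Moreover $\Sigma^2(k)/k^2$ is non-decreasing and tends to $\Sigma^2$ as $k\to0$
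(\cite{Iv1}, \cite[\S1]{Iv2}). The lower bound for $\lim_{k\to1}\Sigma^2(k)$
recorded in~\cite{Iv2} is $0.93$.

\begin{Cor}\label{cor:appl}
The following bounds hold.
\begin{itemize}
\item[(i)] $D(k)>1+0.947\,k^2$ for all sufficiently small $k>0$.
\item[(ii)] $\Sigma^2(k)>0.947\,k^2$ for all $0<k<1$. In particular, for each such
$k$ we have $B_k(\tau)>0.236\,k^2|\tau|^2$ for all sufficiently small $\tau\ne0$.
\item[(iii)] There is a conformal map $h$ onto a quasidisc with
$C_{\mathrm{LIL}}(h)>0.973$.
\end{itemize}
\end{Cor}

\begin{proof}
Statement (i) follows from Corollary~\ref{cor:Sigma} and~\eqref{eq:Ivrii1}. The
monotonicity gives $\Sigma^2(k)\ge\Sigma^2k^2$, which together
with~\eqref{eq:Ivrii2} proves (ii). For (iii) take $k$ close to~$1$
in~\eqref{eq:Ivrii2} and note that $0.973^2<0.947$.
\end{proof}

\medskip
\noindent{\bf Open problem.} Is the $P$-invariant optimal state of
Theorem~\ref{thm:main}\,(ii) unique, and for $\alpha=\beta=1$ is its zero set a
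small deformation of the triangular lattice?

\end{document}
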